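\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbf R}\newcommand{\CC}{\mathbf C}\newcommand{\KK}{\mathbf K}
\newcommand{\DD}{\mathbf D}\newcommand{\EE}{\mathbf E}\newcommand{\HH}{\mathbf H}
\newcommand{\Sph}{\mathbf S}\newcommand{\cN}{\mathcal N}\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}\newcommand{\fc}{\mathfrak c}\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fI}{\mathfrak i}\newcommand{\fj}{\mathfrak j}\newcommand{\fk}{\mathfrak k}
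\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fs}{\mathfrak s}\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}
\newcommand{\so}{\mathfrak{so}}\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\fsp}{\mathfrak{sp}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Conf}{Conf}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Rk}{Rk}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\gr}{gr}

\title[Classification of conformal lattice actions]{Classification of conformal actions of higher rank lattices in small signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice, uniform or not, in a simple Lie group $G$ of real rank at least $2$. We classify the unbounded conformal actions of $\Gamma$ on closed pseudo-Riemannian manifolds of signature $(p,q)$, for every $(p,q)$ such that $\fg$ does not embed into $\so(p,q)$. The manifold is conformally flat, and the action comes from the universal cover of $G$ up to a compact error. Apart from coverings in two low cases, the manifold is the quotient of an explicit domain of $\Sph^p\times\Sph^q$ by a convex cocompact group centralizing $G$. This extends theorems of Pecastaing on uniform lattices of real rank $\min(p,q)+1$. Below that rank incomplete manifolds appear, including families built from Fuchsian and Kleinian groups.
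\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Zimmer program predicts that a higher rank lattice $\Gamma<G$ can preserve a rigid geometric structure on a closed manifold only for algebraic reasons. For a pseudo-Riemannian metric of signature $(p,q)$, cocycle super-rigidity shows that an unbounded isometric action requires an embedding $\fg\hookrightarrow\so(p,q)$. Conformal actions escape this obstruction, because they need not preserve a measure. The subject of this article is the whole range of signatures in which the obstruction holds. We determine all the closed manifolds and all the unbounded conformal actions in this range.

\subsection{Earlier results}

For a conformal action of $G$ itself, Zimmer \cite{Z87} proved that $\Rk_\R G\le\min(p,q)+1$. Bader--Nevo \cite{BN} and Frances--Zeghib \cite{FZ} showed that in the case of equality the manifold is a quotient of the universal cover of the Einstein universe. Using the methods of \cite{BFH,BRHW2}, Pecastaing obtained a counterpart for lattices.

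\begin{theorem*}[\cite{P1}, Theorem 1, and \cite{P2}, Theorem 2]
Suppose that a uniform lattice of $G$ has an unbounded conformal action on a closed manifold $M$ of signature $(p,q)$. Then $\Rk_\R G\le\min(p,q)+1$. If equality holds, $M$ is conformally flat. If in addition $\min(p,q)\ge2$, then $M$ is the Einstein universe or its double cover.
\end{theorem*}

The geometric conclusions only concern the algebras $\so(r,b)$, the only ones which reach this rank. For most other groups the least possible value of $\min(p,q)$ is much larger than $\Rk_\R G-1$. The uniformly contracting sequences used in \cite{P1,P2} may then fail to exist, and the manifold need not be covered by the model.

\subsection{Kleinian examples}\label{ss:examples}

Put $V=\R^{p+1,q+1}$ and $H=O(V)$. Let $\EE\simeq\Sph^p\times\Sph^q$ be the space of null rays of $V$, which is the double cover of the Einstein universe. Suppose that $\fg$ does not embed into $\so(p,q)$. Let $\rho:\fg\to\fh$ be a non-trivial representation and let $Z<H$ be its centralizer.

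We show in Section \ref{s:rep} that $Z$ acts properly and transitively on a real hyperbolic space $\HH$ of dimension $0$, $1$, $2$ or $3$, and we give an explicit $Z$-equivariant map $\varpi:\EE\to\HH\cup\partial\HH$. For a discrete subgroup $\Delta<Z$ with limit set $L_\Delta\subset\partial\HH$, put
\[
\Omega_\Delta=\EE\setminus\varpi^{-1}(L_\Delta),\qquad \Sigma=\varpi^{-1}(\partial\HH),\qquad \EE^\circ=\EE\setminus\Sigma .
\]
These sets are invariant under the universal cover $\widetilde G$ of $G$. If $\Delta$ is convex cocompact (finite groups are allowed) and acts freely on $\Omega_\Delta$, then $\Delta\backslash\Omega_\Delta$ is a closed manifold with a conformal action of $\widetilde G$. Domains of this kind were studied by Frances \cite{F05} and Guichard--Wienhard \cite{GW}.

\begin{example}
For $\SL(m,\R)$ acting on $V=\R^m\oplus(\R^m)^*$, we have $Z=\R^*$. An infinite cyclic group $\Delta$ gives a Hopf-type manifold of signature $(m-1,m-1)$.
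\end{example}

\begin{example}
For $\Sp(2m,\KK)$ acting on $V=\KK^{2m}\otimes\KK^2$, with $m\ge3$ and $\KK=\R$ or $\CC$, we have $Z=\SL(2,\KK)$. So each torsion-free convex cocompact subgroup of $\SL(2,\R)$ gives an action of $\Sp(2m,\mathbf Z)$ in signature $(2m-1,2m-1)$. Kleinian groups give actions of the lattices of $\Sp(2m,\CC)$ in signature $(4m-1,4m-1)$.
\end{example}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $G$ be a connected simple Lie group with finite center and real rank at least $2$, and let $\Gamma<G$ be any lattice. Let $M$ be a closed connected pseudo-Riemannian manifold of signature $(p,q)$, with $n=p+q\ge3$, and let $\Gamma\to\Conf(M)$ have unbounded image. Assume that $\fg$ does not embed into $\so(p,q)$. Then:
\begin{enumerate}
\item $M$ is conformally flat, and its holonomy centralizes a non-trivial representation $\rho:\fg\to\so(p+1,q+1)$.
\item The representation $\rho$ integrates to a conformal action of $\widetilde G$ on $M$. Every $\gamma$ in the preimage $\widetilde\Gamma<\widetilde G$ of $\Gamma$ acts, through $\Gamma$, as $\gamma\, k(\gamma)$. Here $k$ is a homomorphism from $\widetilde\Gamma$ to a compact subgroup of $\Conf(M)$ which commutes with $\widetilde G$.
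\item $M$ is conformally and $\widetilde G$-equivariantly diffeomorphic to $\Delta\backslash\Omega_\Delta$, for a convex cocompact subgroup $\Delta<Z$. The only exceptions occur when $\min(p,q)=1$, or when $\fg=\fsl(3,\R)$ and $(p,q)=(2,2)$. In these cases $M$ may also be a quotient of the universal cover of $\EE^\circ$, respectively $\R\times\Sph^{n-1}$ and $\R\times\Sph^3$, by a group commuting with $\widetilde G$.
\end{enumerate}
\end{theorem}

The hypothesis holds whenever $\Rk_\R G>\min(p,q)$. Thus (1) contains the main theorem of \cite{P1} and extends it to non-uniform lattices. By Lemma \ref{lem:rep} and the list which follows it, $Z$ is compact unless $\fg$ is special linear, is symplectic over $\R$ or $\CC$, or is one of six forms of $E_6$ and $E_7$. For all other $\fg$, the manifold is therefore a quotient of the universal cover of the Einstein universe.

\begin{remark}
The hypothesis cannot be removed. The group $\SL(m,\mathbf Z)$ acts isometrically on the torus $(\R^m\oplus(\R^m)^*)/\mathbf Z^{2m}$, of signature $(m,m)$. Its action on homology has infinite image, so (2) fails. We make no claim when $\fg$ embeds into $\so(p,q)$. Non-flat examples exist in that range (see the introduction of \cite{P2}).
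\end{remark}

\subsection{Organization of the article and ideas of proofs}

Section \ref{s:rep} contains the representation theory. As in \cite{P1}, we then consider the suspension of the action and the measures on it which are invariant under the Iwasawa subgroup $AN$. In Section \ref{s:leaf} we lift their leafwise measures to the Cartan bundle, where they live on nilpotent groups of formal Killing fields. We apply to them the high entropy method of Einsiedler and Katok \cite{EK}. (For another use of measure rigidity on the suspension, see \cite{BRHW3}.) In Section \ref{s:alg} we turn the resulting Lie algebra into a representation $\rho$ on $V$.

In Section \ref{s:flat} we show that $\rho$ governs the dynamics of one well chosen flow. That flow would expand any non-zero curvature, so $M$ is flat. In Section \ref{s:ext} we attach a unique representation to every point of $M$, by a density argument modeled on the proof of Margulis' factor theorem \cite[Ch.~IV]{Ma}. This extends the action. Section \ref{s:global} identifies the manifold.

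\subsection{Conventions and notations}

The hypotheses of Theorem \ref{thm:main} are in force throughout. We fix an Iwasawa decomposition $G=KAN$. A \emph{module} is a finite dimensional real $\fg$-module, and roots and weights are restricted ones. If an irreducible module has highest weight $\lambda$, then $\lambda^*$ denotes the highest weight of its dual. For a dominant $a\in\fa\setminus\{0\}$, let $\fn_a$ be the sum of the root spaces whose root is positive on $a$. For a simple root $\alpha$, we fix a dominant $a_\alpha$ on which $\alpha$ is the only vanishing simple root.

In a non-trivial irreducible module, the vectors killed by $\fn_a$ form the top eigenspace of $a$, and its eigenvalue is positive. We will often use this as follows.

\begin{fact}\label{fact}
If $v\neq0$ is a vector of a module such that $\fn_av=0$ and $av=cv$ with $c\le0$, then $c=0$ and $v$ is $\fg$-invariant.
\end{fact}

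We fix a null vector $\ell\in V$ and let $P\simeq(\R_{>0}\times O(p,q))\ltimes\R^n$ be the stabilizer of its ray. By hypothesis, every homomorphism $\fg\to\fp$ is zero. We put
\[
T=\fh/\fp=\Hom(\R\ell,\ell^\perp/\R\ell),\qquad \mathsf C=\Lambda^2T^*\otimes\fh\subset\Lambda^2\fh^*\otimes\fh .
\]

\section{Representations of small signature}\label{s:rep}

For any module $U$, the module $U\oplus U^*$ is orthogonal of signature $(\dim U,\dim U)$. So every non-trivial module has dimension greater than $\min(p,q)$.

\subsection{The centralizer}

\begin{lemma}\label{lem:rep}
Let $\rho:\fg\to\fh$ be non-trivial. Then $V$ is an orthogonal sum $V_0\oplus V_1$, where $V_0$ is a definite trivial module, and $Z=O(V_0)\times Z_1$. One of the following holds.
\begin{enumerate}
\item[(i)] $V_1$ is irreducible and $Z_1$ is compact.
\item[(ii)] $V_1=W\oplus W^*$ with $W\not\simeq W^*$, and $Z_1=\DD^*$, where $\DD=\End_\fg W$.
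\item[(iii)] $V_1=W\otimes_\KK\KK^2$ with $W$ symplectic over $\KK=\R$ or $\CC$, and $Z_1=\SL(2,\KK)$.
\end{enumerate}
In (ii) and (iii), $W$ is irreducible and totally isotropic. Every non-zero totally isotropic submodule of $V$ is irreducible, non-trivial and of dimension $\min(p,q)+1$.
\end{lemma}

\begin{proof}
Let $V_1$ be minimal among the non-trivial non-degenerate submodules. If $V_0=V_1^\perp$ were indefinite, $\fg$ would embed into $\so(p,q)$. So $V_0$ is definite, and hence trivial. If $V_1$ is irreducible, $Z_1$ consists of elements of norm one in a division algebra.

Otherwise $V_1=W\oplus W^*$ with $W$ irreducible and totally isotropic. A non-zero invariant symmetric form on $W$ would have a non-degenerate graph, against minimality. So all invariant bilinear forms on $W$ are skew. If there is none, we get (ii). If there is one, its adjoint anti-involution on $\DD$ is the identity, so $\DD$ is commutative and we get (iii). The last assertion follows.
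\end{proof}

In (ii) and (iii), $W$ is a non-trivial module of least dimension and is not orthogonal. By the tables of \cite{OV}, case (ii) can only occur for $\fsl(m,\DD)$, $\fe_{6(6)}$, $\fe_{6(-26)}$ and $\fe_6(\CC)$. Case (iii) can only occur for $\fsp(2m,\KK)$ with $m\ge3$, $\fe_{7(7)}$, $\fe_{7(-25)}$ and $\fe_7(\CC)$. For this second list, exactly one simple root is not orthogonal to the highest weight of $W$, and the opposition involution is trivial.

We fix once and for all a dominant $a_0\in\fa\setminus\{0\}$ which is invariant under the opposition involution. If $\fg$ is in the second list, we require that this simple root vanish on $a_0$. Note that $\lambda(a_0)=\lambda^*(a_0)$ for every highest weight $\lambda$.

\subsection{The map $\varpi$}

In case (i), $\HH$ is a point and $\Sigma=\emptyset$. In the other cases, $\varpi$ depends only on the $V_1$-component of a null vector, which is non-zero. In case (ii), $\HH=\R$ and $\varpi(v+f)=\log(|v|/|f|)\in[-\infty,\infty]$, for norms invariant under the unit sphere of $\DD$. In case (iii), fix a Hermitian product on $W$. Then $\varpi(v_1,v_2)$ is the Gram matrix of $(v_1,v_2)$ up to scale, which is a point of the closed hyperbolic plane or $3$-space.

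The fibers of $\varpi$ over $\partial\HH$ are the spheres of the non-zero totally isotropic submodules. Since $\varpi$ is continuous, equivariant and onto, $Z$ acts properly and cocompactly on $\EE^\circ$. Likewise a discrete group $\Delta<Z$ acts properly on $\Omega_\Delta$, and it acts cocompactly exactly when it is convex cocompact.

The codimension of $\Sigma$ is $\dim W-1+\dim V_0$ in case (ii), and at least $\dim W-3\ge 3$ in case (iii). So it is at least $3$, except for $\fsl(3,\R)$ in signature $(2,2)$, where it is $2$ and $\EE^\circ\simeq SO(3)\times\R$.

\begin{lemma}\label{lem:metric}
A $Z$-invariant Riemannian metric on $\EE^\circ$ is complete, and dominates a constant multiple of the round metric of $\EE$.
\end{lemma}

\begin{proof}
Completeness follows from cocompactness. For $[v]$ in a compact subset of $\EE^\circ$ we have $|zv|\ge c\|z\|\,|v|$ for all $z\in Z$. So the round derivatives of the elements of $Z$ are uniformly bounded on that subset, and we conclude by cocompactness.
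\end{proof}

\subsection{Two obstructions}

\begin{lemma}\label{lem:nocurv}
If $\rho:\fg\to\fh$ is non-trivial, no non-zero element of $\mathsf C$ is $\rho(\fg)$-invariant.
\end{lemma}

\begin{proof}
The kernel of such a $2$-form is a submodule of $\fh$ which contains $\fp$ and has codimension at least $2$. Its orthogonal is a submodule of dimension at least $2$ contained in $\fp^\perp=\ell\wedge\ell^\perp$. The images in $V$ of its non-zero elements intersect exactly in $\R\ell$. So $\R\ell$ is invariant, contradicting Lemma \ref{lem:rep}.
\end{proof}

\begin{lemma}\label{lem:count}
Suppose that $\fa$ acts diagonalizably and conformally on $T$. Then $T$ cannot contain, as an $\fa$-module, a sum $U_1\oplus U_2\oplus\fg/\fq$, where $\fq$ is a proper standard parabolic subalgebra and each $U_i$ is a non-trivial irreducible $\fg$-module twisted by a character of $\fa$.
\end{lemma}

\begin{proof}
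Assume that it does. We show that $\fg$ embeds into $\so(p,q)$. There is $c\in\fa^*$ such that the quadratic form pairs $T^{c+x}$ with $T^{c-x}$. So the weight spaces lying strictly on one side of a hyperplane through $c$ span a totally isotropic subspace. Also $\max(p,q)\ge\min_i\dim U_i$.

Choose $\delta$ as in the table below, and call a root \emph{thick} if its multiplicity is at least $\delta$. In each row, for every dominant $\lambda\ne0$ there is a thick positive root $\beta\ne\lambda$ with $\langle\lambda,\beta\rangle>0$. In the module of highest weight $\lambda$, the non-zero weight $\lambda-\beta$ then has multiplicity at least $\delta$, by $\fsl_2$-theory.

Let $o$ be the least size of a non-zero Weyl orbit, and let $t$ be a lower bound for the number of thick roots in $\fg/\fq$. Away from $c$, the three summands provide at least $2(o-1)+(t-1)$ independent weight subspaces of dimension $\delta$. Hence
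\[
\min(p,q)\ \ge\ \mathsf b:=\delta\,(o-1+\lfloor t/2\rfloor).
\]
In the table, $r$ is the real rank and the last column is the signature of an orthogonal module. In the second and third rows, $\delta=1$ for the split form and $\delta=2$ for the complex form.

\begin{center}\footnotesize
\begin{tabular}{l|c|c|c|l}
$\fg$&$\delta$&$o$&$t$&signature\\\hline
$\fsl(m,\DD)$, $m\ge3$&$\dim\DD$&$m$&$m-1$&$(\delta m,\delta m)$\\
$B_{r\ge3},C_{r\ge2},D_{r\ge4}$&$1,2$&$2r$&$2r-2$&$(\delta e,\delta e)$, $e=2r+1,2r,2r$\\
$G_2,F_4,E_6,E_7,E_8$&$1,2$&$6,24,27,56,240$&$5,15,16,27,57$&$(\delta e,\delta e)$, $e=7,26,27,56,248$\\
$\so(r,b)$, $b>r$; $\su(r,b)$&$1$&$2r$&$2r-2$&$(r,b)$; $(2r,2b)$\\
$\fsp(r,b)$&$3$&$2r$&$1$&$(4r,4b)$\\
$\so^*(2m)$, $m\ge5$&$4$&$2\lfloor m/2\rfloor$&$1$&$(2m,2m)$\\
$\fe_{6(2)},\fe_{7(-5)},\fe_{8(-24)}$&$2,4,8$&$24$&$1$&$(38,40),(64,69),(112,136)$\\
$\fe_{6(-14)}$&$6$&$4$&$3$&$(22,32)$
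\end{tabular}
\end{center}

In each row, the first entry of the signature is at most $\mathsf b$. The second entry is at most $\mathsf b$, or at most the least dimension of a non-trivial module. This gives the embedding. Two algebras remain. For them we use that $\min(p,q)$ is at least half the codimension of $T^c$.

For $\fe_{7(-25)}$ it suffices to reach $56$. We have $\dim U_i\ge56$ and $o=6$, and we may take $\delta=8$. So every weight space of $U_i$ has codimension at least $47$: use the Weyl orbit for a non-zero weight, and the orbit of $\lambda-\beta$ for the zero weight. In $\fg/\fq$ the codimension is at least $27-8$. The total is at least $113$.

For $\fe_{6(-26)}$ it suffices to reach $27$, and we may take $\fq$ maximal, so that $\fg/\fq$ has two weights of multiplicity $8$. The two modules of dimension $27$ have three weights of multiplicity $8$ and three of multiplicity $1$. The other modules have dimension at least $78$, and their weight spaces have codimension at least $27$. This is clear for a non-zero weight. If $0$ is a weight, the orbits of $\lambda$ and $\lambda-\beta$ either are distinct or form one orbit of size $6$.

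So the codimension of $T^c$ is at least $53$, unless both $U_i$ have dimension $27$ and $c$ has multiplicity $8$ in all three summands. Then $U_i$ has weights $c+x_i$ and $c+y_i$ of multiplicity $8$, where $x_i,y_i$ are roots at angle $\pi/3$, and weights $c\pm(x_i-y_i)$ and $c+x_i+y_i$ of multiplicity $1$. Take a generic half-plane at $c$ containing three of the five remaining $8$-dimensional spaces. It contains one of $c\pm(x_i-y_i)$ for each $i$. It also contains one of $c\pm(x_1+y_1)$, and both are weights of $T$. Its total multiplicity is at least $24+2+1$.
\end{proof}

\section{Leafwise measures in the Cartan bundle}\label{s:leaf}

\subsection{The suspension}

Let $(B,\omega)$ be the normal Cartan geometry of $M$, modeled on $\EE=H/P$, and let $\cT=B\times_PV$ be the tractor bundle \cite{CS}. The curvature is the $P$-equivariant function $\kappa:B\to\mathsf C$ defined by
\[
\kappa(v,w)=[v,w]-\omega([\omega^{-1}v,\omega^{-1}w]).
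\]
It vanishes identically if and only if $M$ is conformally flat, and it always satisfies
\begin{equation}\label{eq:torsion}
\kappa(v,w)\,\ell=0 .
\end{equation}

Put $X=\Gamma\backslash(G\times M)$ and $\hat X=\Gamma\backslash(G\times B)$. The group $G$ acts on $X$ by $h[g,x]=[gh^{-1},x]$. The left-invariant fields of $G$ and the $\omega$-constant fields of $B$ give a vector field on $\hat X$ for each $v\in\fg\oplus\fh$. We write $y\exp v$ for its time-one map, where defined.

We identify $X$ measurably with $D\times M$, where $D\subset G$ is a Dirichlet domain, and we use norms coming from $M$. The distance to a base point of $\Gamma\backslash G$ has finite moments of all orders, and $\Gamma$ is undistorted in $G$ \cite{LMR}. So the cocycles below are log-integrable to all orders for any measure which projects to the Haar measure. The smooth ergodic theory of \cite{BRHW1} applies to such measures, also for non-uniform $\Gamma$ \cite[Section 2]{BRHW2}.

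Call a probability measure on $X$ \emph{admissible} if it is $AN$-invariant, $A$-ergodic, and projects to the Haar measure. By the theorems of Mautner and Moore, an $AN$-invariant measure which projects to the Haar measure is an average of admissible ones. We fix an admissible measure $\mu$ until the end of Section \ref{ss:recurrence}.

\subsection{Lyapunov frames}

Let $J$ be the family of all derivatives of $\kappa$ along constant fields. Orbits of algebraic actions are locally closed, and the stabilizers of the finite jets eventually stabilize. By ergodicity, $J$ therefore takes values in a single orbit $Pw$ over almost every point. Let $P_w$ be the stabilizer of $w$.

Let $\fk\subset\fh$ be the space of vectors along which $J$ has zero derivative at a frame where $J=w$. It depends only on $w$. This is the space of \emph{Killing generators} of Nomizu and Gromov (see \cite{Me}). It is a Lie algebra for the bracket $[v,v']-\kappa(v,v')$, by the Jacobi identity for vector fields. Its subalgebra $\fk\cap\fp$ is the Lie algebra of $P_w$. Brackets with elements of $\fk\cap\fp$ are the same in $\fk$ and in $\fh$.

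Read in a frame, the Oseledets splitting of $\cT$ is a grading $V=\bigoplus V^\chi$ by linear forms $\chi\in\fa^*$. Let $s(a)$ act on $V^\chi$ by $\chi(a)$. Invariant subbundles of tensor bundles are graded, and invariant tensors have exponent zero. So $s(\fa)\subset\fk\cap\fp$ in frames where $J=w$. By ergodicity again, $s$ is almost everywhere conjugate under $P_w$ to a fixed map, still denoted $s$.

Let $Y\subset\hat X$ be the set of frames, over a set of full measure, in which $J=w$ and the splitting is given by $s$. It is a principal bundle whose group $C$ is the centralizer of $s$ in $P_w$. The algebra $\hat\fa=\{(a,s(a))\}$ grades $\fg\oplus\fh$, $\fg\oplus\fk$ and $T$. The group $A$ acts on $Y$ by $e^ay=y\exp(-a,-s(a))$, and
\begin{equation}\label{eq:equiv}
e^a(y\exp v)=(e^ay)\exp(e^{\chi(a)}v)\quad\text{for $v$ of weight $\chi$.}
\end{equation}
Oseledets' theorem says that
\begin{equation}\label{eq:tempered}
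e^{ta}y=[g_t,b_tp_t],\quad\text{with $g_t\in D$, $b_t$ in a fixed compact set, and $\|p_t\|=e^{o(t)}$.}
\end{equation}

\subsection{Stable leaves as nilpotent groups}

A \emph{sector} is a convex cone $\Lambda\subset\fa^*\setminus\{0\}$ of dimension at most $2$ whose closure contains no line. A superscript $\Lambda$ denotes the sum of the weight spaces with weight in $\Lambda$. Choose a finite set $\mathcal A\subset\fa$ of generic elements such that, among the weights of $\fg\oplus\End V$, those in $\Lambda$ are exactly those which are negative on all of $\mathcal A$. Let $\cW^\Lambda$ be the intersection of the stable foliations of the elements of $\mathcal A$ \cite[Section 4]{BRHW1}. Let $\cN^\Lambda$ be the simply connected nilpotent group with Lie algebra $(\fg\oplus\fk)^\Lambda$. The use of the exponential map in the next proof follows Frances \cite{F12}.

\begin{lemma}\label{lem:leaves}
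For $y\in Y$ over $z$, the flows of $(\fg\oplus\fk)^\Lambda$ define a right action of $\cN^\Lambda$ on the orbit of $y$, and this orbit projects into $\cW^\Lambda(z)$. After discarding a null set, for every $z'\in\cW^\Lambda(z)$ there is a unique $k\in\cN^\Lambda$ such that $yk$ is a point of $Y$ over $z'$.
\end{lemma}

\begin{proof}
By \eqref{eq:equiv} and \eqref{eq:tempered}, a concatenation of flows of $(\fg\oplus\fh)^\Lambda$ becomes exponentially short under $e^{ta}$, $a\in\mathcal A$. So it is defined at $y$, and its endpoint satisfies \eqref{eq:tempered} and lies over $\cW^\Lambda(z)$.

Apply Taylor's formula at $b_t$ to a finite part of $J$ and pull it back to $y$. The remainder tends to zero if the order is large. Hence that part of $v\mapsto J(y\exp v)$ is a polynomial on $(\fg\oplus\fh)^\Lambda$. Its coefficients are given by $w$, so it is equivariant under $e^{s(\fa)}$ and constant on $(\fg\oplus\fk)^\Lambda$. By iteration, $J=w$ on the whole orbit of $y$ under the flows of $(\fg\oplus\fk)^\Lambda$. This orbit is an immersed submanifold on which these fields are complete and have the brackets of $\fg\oplus\fk$. This gives the action.

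The map $v\mapsto y\exp v$ induces a submersion at $0$ from $(\fg\oplus\fh)^\Lambda$ to $\cW^\Lambda(z)$, and this map is onto by recurrence. Let $y'=y\exp v$ lie over $z'$. Then $J(y')\in Pw$, and $e^{ts(a)}J(y')\to w$ for all $a\in\mathcal A$. In an algebraic homogeneous space of $P$, the points attracted in this way to a fixed point of $e^{s(\fa)}$ form its orbit under $\exp\fp^\Lambda$. So after multiplying $y'$ by an element of $\exp\fp^\Lambda$ we have $J(y')=w$.

By \eqref{eq:tempered}, the Oseledets splitting read in $y'$ has the same forward filtrations as $s$ for $a\in\mathcal A$. It is thus attracted to $s$. The same argument in $P_w/C$ shows that, after multiplying by an element of $\exp(\fk\cap\fp)^\Lambda$, we have $y'\in Y$.

The orbits of $y$ and $y'$ are exponentially asymptotic under each $a\in\mathcal A$. Taking local logarithms along them and using \eqref{eq:equiv}, we get $y'=y\exp v'$ with $v'\in(\fg\oplus\fh)^\Lambda$. Near $0$, the level set $\{v:J(y\exp v)=w\}$ lies in a submanifold with tangent space $(\fg\oplus\fk)^\Lambda$, and it contains that subspace. Being invariant under a contraction, it equals that subspace. So $y'\in y\cN^\Lambda$.

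Finally, suppose that $yk=yc$ with $c\in C$. Applying $e^{ta}$ at recurrence times shows that $p_tcp_t^{-1}$ is exponentially close to $1$. Hence $c=1$, and then $k=1$.
\end{proof}

So the conditional measures of $\mu$ along $\cW^\Lambda$ define \emph{leafwise measures} $m^\Lambda_y$ on $\cN^\Lambda$, up to scale, with the usual properties \cite[Section 6]{EL}:
\begin{itemize}
\item the identity lies in the support, and $m_{yk}^\Lambda\propto k^{-1}m_y^\Lambda$ when $yk\in Y$;
\item they are equivariant under $A$ and $C$;
\item if $\Lambda'\subset\Lambda$, the conditional measure of $m_y^\Lambda$ on $k\cN^{\Lambda'}$ is $k\,m_{yk}^{\Lambda'}$.
\end{itemize}

For $a$ positive on $\Lambda$, let $h(a|\Lambda)$ be the entropy of $e^a$ along $\cW^\Lambda$. We use the following results of \cite{BRHW1} (Part 2 and Section 13).
\begin{itemize}
\item[(E1)] There is an $e^a$-increasing partition $\xi$ subordinate to $\cW^\Lambda$. The conditional measure of $(e^{-Na}\xi)(z)$ in $\xi(z)$ is $e^{-Nh(a|\Lambda)+o(N)}$.
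\item[(E2)] $h(a|\Lambda)$ is the sum of the entropies along the rays of $\Lambda$. The entropy along $\R_{>0}\chi$ is a constant multiple of $\chi(a)$.
\item[(E3)] For a ray $\Lambda$, the entropy $h(a|\Lambda)$ is the sum of $\Tr(\ad a|_{\fg^\Lambda})$ and of the entropy along the intersection of $\cW^\Lambda$ with the fibers of $X\to\Gamma\backslash G$.
\end{itemize}

\subsection{Product structure}

In \cite{EK} the next lemma is proved with an element which acts isometrically on one factor. Here that action is only subexponential. We use instead an entropy comparison in the spirit of Ledrappier \cite{Le}.

\begin{lemma}\label{lem:product}
Let $\Lambda_1$ be an extreme ray of a sector $\Lambda$, and put $\Lambda'=\Lambda\setminus\Lambda_1$. For almost every $y$, the measure $m^\Lambda_y$ is proportional to the image of $m_y^{\Lambda'}\otimes m_y^{\Lambda_1}$ under the product map $\cN^{\Lambda'}\times\cN^{\Lambda_1}\to\cN^\Lambda$.
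\end{lemma}

\begin{proof}
We first read partitions in the groups. Let $M_1\to M$ be the compact bundle of tuples of subspaces of $\cT$ of dimensions $\dim V^\chi$. The Oseledets splitting lifts $\mu$ to the suspension $X_1$ of $M_1$, and every frame defines a point of $X_1$. By Lemma \ref{lem:leaves}, the lift does not change the leaves up to null sets, nor the entropies. The map $k\mapsto yk$ immerses $\cN^\Lambda$ in a leaf of $X_1$.

For a partition of $X_1$ as in (E1), the \emph{cell} of $y$ is the identity component of the interior of the preimage of its atom. Cells are bounded and shrink to the identity under the dynamics, because a small atom misses the image of a small sphere. They satisfy the estimate in (E1), in probability.

Choose $a$ vanishing on $\Lambda_1$ and positive on $\Lambda'$, and choose $b$ positive on $\Lambda$. Put $h=h(a|\Lambda')$ and $m'=m_y^{\Lambda'}$. Take $\xi$ as in (E1) for $(a,\Lambda')$, and let $O_j\subset\cN^{\Lambda'}$ be the cell of $y$ for $e^{-ja}\xi$. Normalize $m'$ by $m'(O_0)=1$.

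Fix an even integer $r$ and $\epsilon>0$, and take $\eta$ as in (E1) for $(a+2\epsilon b,\Lambda)$. For a large multiple $N$ of $r$, restrict $m^\Lambda_y$ to the cell of $e^{\epsilon Nb}\eta$, which we call the big cell. Normalize it, and let $\bar m_y$ be its projection to $\cN^\Lambda/\cN^{\Lambda_1}\simeq\cN^{\Lambda'}$.

The following statements hold with probability tending to $1$ as $N\to\infty$. The constants $c_i$ do not depend on $r$ or $\epsilon$. The big cell contains $O_0$. The cell of $e^{-N(a+\epsilon b)}\eta$ lies in the big cell and projects into $O_N$, as one sees at $e^{Na}y$, where it is exponentially small. By (E1) and (E2),
\[
\bar m_y(O_N)\ge e^{-N(h+c_1\epsilon)},\qquad m'(O_N)\le e^{-N(h-\epsilon)} .
\]
So the ratios $L_j=\bar m_y(O_j)/m'(O_j)$ satisfy $L_0\le1$ and $L_N\ge e^{-c_2\epsilon N}$. Put
\[
\beta_j=\sum_Q\big(m'(Q\,|\,O_j)\,\bar m_y(Q\,|\,O_j)\big)^{1/2}\le1,
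\]
where $Q$ runs over the cells of level $j+r$ in $O_j$. On the probability space $(O_0,m')$, the sequence $L_{ir}^{1/2}/(\beta_0\beta_r\cdots\beta_{(i-1)r})$ is a supermartingale. Markov's inequality gives $\beta_0\beta_r\cdots\beta_{N-r}\ge e^{-c_3\epsilon N}$. Therefore, for large $N$, there is $j<N$ for which $1-\beta_j$ has expectation at most $c_4\epsilon r$.

Transport the measures $\bar m_y$ by $e^{(j+r/2)a}$. We take $\epsilon$ small in terms of $r$, and then $N$ large. The new family has two properties, with probability as close to $1$ as we like.
\begin{itemize}
\item The measures $\bar m_y$ and $m_y^{\Lambda'}$, normalized on $O_{-r/2}$, are arbitrarily close in total variation on the partition into cells of level $r/2$.
\item We have $\bar m_{yk}=k^{-1}\bar m_y$ for all $k$ in a prescribed compact set with $yk\in Y$. Indeed $a$ has no negative exponent on $\Lambda$, so the transported big cell is still exponentially large.
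\end{itemize}
Let $r\to\infty$ with summable errors. By the Borel--Cantelli lemma, $\bar m_y$ converges vaguely, up to scale, to $m_y^{\Lambda'}$ for almost every $y$. Hence $k\,m_{yk}^{\Lambda'}\propto m_y^{\Lambda'}$ on $\cN^\Lambda/\cN^{\Lambda_1}$, for $m_y^\Lambda$-almost every $k$.

Thus almost all conditional measures of $m_y^\Lambda$ on the cosets of $\cN^{\Lambda'}$ have the same projection, so $m^\Lambda_y$ is a product. Disintegrating along $\cN^{\Lambda_1}$ identifies the second factor.
\end{proof}

\subsection{The Lie algebra generated by the supports}

Let $I^\Lambda_y$ be the group of right translations which preserve $m^\Lambda_y$ up to scale. Poincar\'e recurrence for a contracting element shows that it is connected and that it preserves $m_y^\Lambda$ exactly. Let $\fI^\Lambda$ be its Lie algebra. For a ray $\Lambda$, let $\fm^\Lambda\supset\fI^\Lambda$ be the Lie algebra of the smallest connected subgroup containing the support. These algebras form invariant subbundles, so they are graded. For $\chi\ne0$, we write $\fI^\chi\subset\fm^\chi$ for their components of weight $\chi$ when $\Lambda=\R_{>0}\chi$.

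\begin{lemma}\label{lem:entropy}
Almost everywhere, $\fm^\chi$ projects onto $\fg^\chi$. If $\chi$ and $\psi$ are linearly independent, then $[\fm^\chi,\fm^\psi]\subset\fI^{\chi+\psi}$, and $\fm^\psi$ is constant along the orbits of $\cN^{\R_{>0}\chi}$ in $Y$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be a ray and let $\fg'\subset\fg^\Lambda$ be the projection of $\fm^\Lambda$. It is constant by ergodicity. Take increasing partitions $\xi\ge\eta$, subordinate to $\cW^\Lambda$ and to the orbits of $\exp\fg^\Lambda$ in $\Gamma\backslash G$. Then
\[
Nh(a|\Lambda)=H(e^{-Na}\eta\mid\xi)+H(e^{-Na}\xi\mid\xi\vee e^{-Na}\eta).
\]
After division by $N$, the last term tends to the fiberwise entropy in (E3). The first term on the right is at most $N\Tr(\ad a|_{\fg'})+o(N)$, by a volume count in $\exp\fg'$. So (E3) forces $\fg'=\fg^\Lambda$.

In the setting of Lemma \ref{lem:product}, for almost every $k=k'g$ we have $\fI^{\Lambda'}_{yk}=\Ad(g^{-1})\fI^{\Lambda'}_y$. Both algebras are graded, and the grading torus contracts $g$ to $1$, so they are equal. Thus the support of $m^{\Lambda_1}$ normalizes $I^{\Lambda'}$. It follows from the product structure that $\fI^\Lambda=\fI^{\Lambda'}\oplus\fI^{\Lambda_1}$. By induction, $\fI^\Lambda=\bigoplus_{\chi\in\Lambda}\fI^\chi$.

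Now let $\Lambda_1,\Lambda_2$ be the rays of $\chi,\psi$, and let $\Lambda_0$ be the open sector between them. Apply Lemma \ref{lem:product} to the closed sector, removing the two rays in either order. Modulo $\cN^{\Lambda_0}$ we get $m^{\Lambda_1}\otimes m^{\Lambda_2}$, which proves the last assertion. For almost every $(g_1,g_2)$ we also get $m^{\Lambda_0}g_1g_2\propto m^{\Lambda_0}g_2g_1$. So the two supports normalize $I^{\Lambda_0}$ and commute modulo $I^{\Lambda_0}$. The same then holds for their connected hulls.
\end{proof}

Let $\fe\subset\fg\oplus\fk$ be the Lie algebra generated by $\hat\fa$ and all the $\fm^\chi$.

Let $\alpha$ be a simple root, and let $u$ belong to a fixed countable dense subset of its root group. Since $u$ preserves $\mu$, the proof of Lemma \ref{lem:leaves} gives, for almost every $y$, an element $k_u\in\exp(\fk\cap\fp)^{\R_{>0}\alpha}$ such that $y\cdot(u^{-1},k_u)\in Y$. The pair $(u^{-1},k_u)$ lies in the support of the leafwise measure. Let $\fs^+\subset\fe$ be generated by the homogeneous components of all the $\log(u^{-1},k_u)$, and put $\fs=\hat\fa\oplus\fs^+$.

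\begin{proposition}\label{prop:algebra}
Almost everywhere, $\fe$ has a graded ideal $\fj$ with the following properties.
\begin{enumerate}
\item[(a)] $\fj$ projects onto $\fg$ and does not contain $\fg\oplus0$. For $\chi\neq0$, $\fj^\chi\subset\fI^\chi$.
\item[(b)] For $\chi\ne0$, $\fj^\chi\cap(0\oplus\fp)=0$.
\item[(c)] If some weight of $\fj\cap\fk$ does not vanish on $a\in\fa$, then some weight of $T$ is positive on $a$.
\item[(d)] $\fs^+\subset\fn\oplus\fp$ projects onto $\fn$. It is generated by elements whose weights are positive multiples of simple roots. Its homogeneous elements of any other weight lie in $\fj$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\chi\neq0$, let $\fj^\chi$ be the sum of the $[\fm^{\psi_1},\fm^{\psi_2}]$ over linearly independent $\psi_1,\psi_2$ with sum $\chi$. Put $\fj^0=\sum_\chi[\fm^{-\chi},\fj^\chi]$.

We have $[\fm^\psi,\fj^\chi]\subset\fj^{\psi+\chi}$ whenever $\chi\ne0$. This is clear unless $\psi$ is proportional to $\chi$ and $\psi+\chi\ne0$. In that case $\psi$ is independent of $\psi_1$ and $\psi_2$, and we use the Jacobi identity and Lemma \ref{lem:entropy}. The Jacobi identity also shows that $\fj^0$ is spanned by the terms with $\chi$ independent of a given $\psi$. This yields $[\fm^\psi,\fj^0]\subset\fj^\psi$. So $\fj$ is an ideal. Its projection to $\fg$ is an ideal, and it is non-zero because the rank is at least $2$.

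If $\fj\supset\fg\oplus0$, then $\mu$ is invariant under all root groups, hence under $G$. Then $\Gamma$ preserves a probability measure on $M$. Under our hypotheses this is excluded by \cite[Proposition 4.1]{P1}, which covers non-uniform lattices. This proves (a).

Invariance of a leafwise measure under a subgroup of $P$ would contradict the uniqueness in Lemma \ref{lem:leaves}. This proves (b).

In (c), if the weight is positive on $a$, use (b). If it is negative, the conditional measures on the fiberwise stable manifolds of $e^a$ are non-atomic. So the fiber entropy of $e^a$ is positive, and Ruelle's inequality gives a positive fiberwise exponent.

Finally, (d) holds because a bracket involving two different simple roots lies in $\fj$.
\end{proof}

\section{The representation attached to an invariant measure}\label{s:alg}

This section is algebraic. We work at a frame $y$ where Proposition \ref{prop:algebra} holds, and $\kappa$ means $\kappa(y)$.

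\begin{proposition}\label{prop:rep}
We have $\kappa=0$. There is a non-trivial representation $\rho:\fg\to\fh$ whose graph is an ideal of $\fe$ contained in $\fj$. The vector $\ell$ lies in the top eigenspace of $\rho(a_0)$. If $[\ell]\notin\Sigma$, then $s(a_0)=\rho(a_0)$.
\end{proposition}

\subsection{Choice of a Levi factor}

Take a graded Levi subalgebra of $\fj$. One of its simple ideals is the graph of a graded homomorphism $\rho:\fg\to\fk$, which is non-zero by (a). It is not yet a representation on $V$, since the bracket of $\fk$ involves $\kappa$.

Write $\fe\cap\fk=\fc\oplus\fw$, where $\fc$ is the centralizer of $\rho(\fg)$ and $\fw$ is the sum of the non-trivial irreducible submodules. Then $\fw$ lies in the nilradical of $\fj$, and $\tau(a):=s(a)-\rho(a)$ lies in $\fc$. Decompose $\fw$ into irreducible modules on each of which $\tau(\fa)$ acts by a character. We call them \emph{constituents}. The \emph{top weight} $\nu$ of a constituent is the sum of its highest weight and of this character.

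\begin{lemma}\label{lem:one}
At most one constituent has $\nu\ne0$, and it injects into $T$.
\end{lemma}

\begin{proof}
Let $\fw_1$ be the sum of the constituents with $\nu\ne0$. By (b), an element $v\in\fw_1\cap\fp$ has weight zero and commutes with $\fs^+$. Suppose $v\neq0$, and take its non-zero image in a composition factor of the $\fe$-module $\fj\cap\fk$. On this factor $\fw$ acts trivially, and the $\fc$-components of $\fs^+$ raise $\tau$-weights. So a component of $v$ of lowest $\tau$-weight is killed by $\rho(\fn)$. It is a highest weight vector with $\nu=0$, which is absurd. Hence $\fw_1$ injects into $T$.

Let $\fq\supset\fa\oplus\fn$ be the projection to $\fg$ of $\fe\cap(\fg\oplus\fp)$. If $\fq=\fg$, this intersection contains the graph of a homomorphism $\fg\to\fp$, that is, $\fg\oplus0$. Then $\fg\oplus0=[\fg\oplus0,\fj]\subset\fj$, against (a). So $\fq$ is proper, and it lies in a proper standard parabolic subalgebra. The image of $\fe$ in $T$, modulo that of $\fe\cap\fk$, is $\fg/\fq$. We conclude by Lemma \ref{lem:count}.
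\end{proof}

\begin{lemma}\label{lem:cases}
We can choose $\rho$ so that one of the following holds.
\begin{enumerate}
\item[(I)] There is a simple root $\alpha$ such that all top weights vanish on $a_\alpha$.
\item[(II)] $\fs$ normalizes the graph of $\rho$, and one constituent has $\nu\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (I) fails, one constituent $U$ has a top weight $\nu$ which is not proportional to a simple root. The others have $\nu=0$, so they contain no weight of $\fs^+$. An element of $\fs^+$ thus reads $(E,\rho(E)+c+v)$, with $c\in\fc$ and $v\in U$.

Neither $[c,U]$ nor $[U,U]$ has a component in $U$: the first has a different $\tau$-weight, and the second is handled by nilpotency. So $(E,v)$ defines a homomorphism $\fs^+\to\fn\ltimes U$. Its image meets $U$ in an $\fn$-submodule. By (b) and (d), the weights of this submodule are multiples of simple roots, so it misses $\nu$ and is zero. Therefore $E\mapsto v$ is a cocycle of weight zero on $\fn$.

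By Kostant's theorem \cite{Ko}, the weights of $H^1(\fn,U)$ have the form $\nu-j\alpha$ with $\alpha$ simple. They are non-zero, so the cocycle is the coboundary of an element $v_0\in U$ of weight zero. Conjugating the Levi factor by $\exp(-v_0)$ gives (II).
\end{proof}

In case (I), let $\fu$ be the subalgebra generated by $\fw$. It is an ideal of $\fe$. In case (II), put $\fu=0$ and let $\alpha$ be any simple root. In both cases $\ff=\rho(\fg)\oplus\fu$ is normalized by $\fs$, and $\tau(a_\alpha)$ has negative eigenvalues on $\fu$. If $\fu=0$, then $\fs$ normalizes the graph of $\rho$.

Moreover, an element of $\fs^+$ whose weight is positive on $a_\alpha$ acts on $\ff$ as $\rho(E)$, where $E$ is its projection to $\fg$. Indeed, in case (I) it has no $\fw$-component, and its $\fc$-component kills $\fw$ because it would raise $\nu(a_\alpha)$.

\subsection{A representation on the associated graded space}

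Let $R\subset\End V$ be the unital associative algebra generated by $\ff$, and put $\bar R=R/\rad R$. The algebra $\fs$ acts on $V$ through its projection to $\fp$, and it normalizes $R$.

\begin{lemma}\label{lem:bar}
We have $\fu\subset\rad R$. There is a non-zero Lie homomorphism $\bar\rho:\fg\to[\bar R,\bar R]$, with skew-adjoint values, such that $[\bar\rho(E),\rho(F)]=\rho([E,F])$ in $\bar R$.
\end{lemma}

\begin{proof}
The multilinear forms $\Tr(v_1\cdots v_m)$ on $\ff$ are $\fs$-invariant. Restrict one of them to a product of eigenspaces of $\tau(a_\alpha)$, with eigenvalues $c_i\le0$. For the action of $\fg$, the restriction is killed by $\fn_{a_\alpha}$ and has $a_\alpha$-eigenvalue $\sum c_i$. By Fact \ref{fact}, it is $\fg$-invariant, and it vanishes if some $v_i$ lies in $\fu$.

Since $\rad R$ is the kernel of the trace form, $\fu\subset\rad R$ and $\fg$ acts on $\bar R$ by derivations. As $\bar R$ is semisimple, each derivation comes from a unique element of $[\bar R,\bar R]$. This defines $\bar\rho$, and uniqueness makes it skew-adjoint.

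Suppose that $\bar\rho=0$. Then $\rho(\fg)\subset\rad R$. By \eqref{eq:torsion}, $\rho([E,F])\ell=[\rho(E),\rho(F)]\ell$. So the $R$-module $S$ generated by $\rho(\fg)\ell$ satisfies $S=(\rad R)S$, and therefore $S=0$. Then $\rho$ is a non-zero homomorphism into $\fp$, which is impossible.
\end{proof}

Let $W\subset V$ be maximal among the totally isotropic subspaces invariant under $R$ and $\fs$, and put $V'=W^\perp/W$. The radical acts trivially on $V'$, since otherwise the last non-zero $(\rad R)^jV'$ would be invariant and totally isotropic. Refine $W\subset W^\perp$ by the spaces $(\rad R)^jW$ and their orthogonals. The graded space $\gr V$ is isometric to $V$, and $\bar\rho$ acts non-trivially on it. The action of $\fs$ on $\gr V$ is the sum of $\bar\rho$ and of a representation commuting with $\bar R$. By Lemma \ref{lem:rep} there are two possibilities.

\emph{Suppose that $W=0$.} Then $\rad R=0$, so $\fu=0$. The commuting representation is zero, since otherwise the top eigenspace of a generic dominant element would be invariant and totally isotropic. So $\fs$ acts on $V$ through $\bar\rho$. It kills $\kappa$, and Fact \ref{fact} and Lemma \ref{lem:nocurv} give $\kappa=0$.

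\emph{Suppose that $W\neq0$.} Then $\gr V=W\oplus V'\oplus W^*$, where $V'$ is definite and $W$ is irreducible under $\bar\rho$, of highest weight $\lambda$. Let $\xi$ act by $1,0,-1$ on the three summands. Since the commutant of $W$ is a division algebra, $\fs^+$ acts on $\gr V$ through $\bar\rho$, and
\[
s(a)=\bar\rho(a)+\sigma(a)\xi\quad\text{on }\gr V,\qquad\text{for some }\sigma\in\fa^*.
\]
Identify $V$ with $\gr V$ by an $s(\fa)$-invariant splitting, and let $\fh=\bigoplus_{j=-2}^2\fh_j$ be the grading defined by $\xi$. Then $\ff$ and $\fs$ act through $\fh_{\ge0}$, and $\fu\subset\fh_{\ge1}$. Write $\rho=\rho_0+\rho_1+\rho_2$ accordingly. Let $\bar\ell$ be the component of $\ell$ of lowest degree. It is a highest weight vector of $W$ or of $W^*$.

\begin{lemma}\label{lem:kappa}
If $W\ne0$, then $\rho_0=\bar\rho$ and $\kappa=0$.
\end{lemma}

\begin{proof}
The operators $[\rho_0(E),\rho_0(F)]-\rho_0([E,F])$ span a $\bar\rho$-submodule which kills $\bar\ell$, by \eqref{eq:torsion}. So they vanish on $W$ and $W^*$. On $V'$ we have $\bar\rho=0$, and hence $\rho_0=0$. Thus $\rho_0$ is a representation. The difference $\bar\rho-\rho_0$ has central values in $[\bar R,\bar R]$, so it is zero.

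Suppose that $\kappa\ne0$, and let $\bar\kappa$ be its component of lowest degree $j$. It belongs to the space $\mathsf C$ defined by $\bar\ell$. It is killed by $\bar\rho(\fn)$ and has $\bar\rho$-weight $-j\sigma$. By Lemma \ref{lem:nocurv}, this weight is dominant and non-zero. So $\sigma\ne0$, and $\sigma$ or $-\sigma$ is dominant.

We claim that $\sigma$ is dominant. If $\rho(\fa)$ were contained in $\fp$, it would kill $\kappa$, and $\bar\kappa$ would have weight zero. So $\rho(\fa)$ does not preserve $\R\ell$. It follows that $\bar\ell\in W^*$, and that some $\rho(a)\ell-\lambda^*(a)\ell$ is a non-zero vector of $W^\perp$ of $s$-weight $\lambda^*-\sigma$. Hence either $\sigma=\lambda^*$, or $\lambda^*-2\sigma$ is a weight of $W$. If $-\sigma$ were dominant, both would be impossible, as $|\lambda^*-2\sigma|>|\lambda|$. This proves the claim.

We now show that $V$ splits. The lowest component of the inclusion $\fu\to\fh_{\ge1}$ is killed by $\fn_{a_\alpha}$, and it is a sum of eigenvectors of $a_\alpha$ with negative eigenvalues. By Fact \ref{fact}, $\fu=0$. So an element $\bar\rho(E)+e_1+e_2$ of the image of $\fs^+$ normalizes $\rho(\fg)$. In degree $1$ this reads
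\[
E\cdot\rho_1=de_1\ \text{ in }\Hom(\fg,\fh_1),\qquad\text{where } de(F)=[\bar\rho(F),e].
\]
The class of $\rho_1$ in the module $\Hom(\fg,\fh_1)/d\fh_1$ is thus killed by $\fn$ and has weight $-\sigma$. By Fact \ref{fact} it is zero. After changing the splitting by the exponential of an element of $\fh_1$ commuting with $s(\fa)$, we have $\rho_1=0$. Then $e_1$ is an invariant of $\fh_1=W\otimes V'$, so $e_1=0$.

In the same way we arrange that $\rho_2=0$, and then $e_2$ is invariant. Invariants of $\fh_2$ have $s$-weight $2\sigma$. This weight is dominant, so it is not a multiple of a simple root. By (d), $e_2=0$.

So $W^*$ is also invariant under $R$ and $\fs$. The claim applies to $W^*$ in place of $W$ and shows that $-\sigma$ is dominant, a contradiction.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:rep}}

Now $\kappa=0$, so $\fk$ is a subalgebra of $\fh$ and $\rho$ is a representation. We must prove that $\fw=0$ and locate $\ell$.

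Suppose that we are in case (I) and that $U$ is a constituent. Then $\fu\ne0$, so $W\neq0$ and $\sigma\ne0$. We split $V$ by the eigenspaces of $\tau(\fa)$. The constituent $U$ lies in $\fh_1=W\otimes V'$ or in $\fh_2=\Lambda^2W$. It kills $W$, so $\ell\notin W$ by (b), and $\ell$ has $s$-weight $\lambda^*-\sigma$.

The top weight of $U$ is $\lambda+\sigma$ or $\lambda+\lambda'+2\sigma$, where $\lambda'$ is a weight of $W$, and it vanishes on $a_\alpha$. Since $-\lambda'(a_\alpha)\le\lambda^*(a_\alpha)$, in both cases $(\lambda+\sigma)(a_\alpha)\le(\lambda^*-\sigma)(a_\alpha)$. So $\ell$ is in the top eigenspace of $s(a_\alpha)$, and no weight of $T$ is positive on $a_\alpha$. This contradicts (c). Hence $\fw=0$ in case (I).

In both cases $\fs$ now normalizes the graph of $\rho$. So it acts on $V$ as $\rho+\tau$, where $\tau$ is a homomorphism from $\fs$ to the Lie algebra of $Z$. If $\tau(\fa)=0$, then $\tau=0$ and $\ell$ is a highest weight vector of $V_1$.

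Otherwise, by Lemma \ref{lem:rep}, $V=W\oplus V_0\oplus W^*$ and $\tau(a)=\sigma(a)\xi$, with $\sigma\ne0$. We may order the summands so that $\tau(\fs^+)$ kills $W$ and maps $W^*$ to $W$. Let $v$ and $f$ be the components of $\ell$ in $W$ and $W^*$. If one of them vanishes, then $\ell$ equals the other, it is a highest weight vector, and $[\ell]\in\Sigma$. If neither vanishes, then $f$ is a highest weight vector and $v$ has $\rho$-weight $\lambda^*-2\sigma$. There are two subcases.
\begin{itemize}
\item If $\tau(\fs^+)=0$, then $v$ is a highest weight vector and $2\sigma=\lambda^*-\lambda$.
\item If $\tau(\fs^+)\ne0$, we are in case (iii) of Lemma \ref{lem:rep}, and by (d) $2\sigma$ is a multiple of a simple root. As $\lambda-2\sigma$ is a weight of $W$, this root is not orthogonal to $\lambda$.
\end{itemize}
In both subcases $\sigma(a_0)=0$, by the choice of $a_0$. This proves the two assertions about $\ell$.

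It remains to exclude case (II). Let $U$ be the constituent which injects into $T$. If $\tau(a_0)=0$, no weight of $T$ is positive on $a_0$, against (c). Otherwise $\ell$ lies in $W$ or $W^*$, say in $W$, and $U$ lies in a single $\fh_j$. So $U$ embeds, with a shift of weights, into $W/\R\ell$, $V_0$ or $W^*\cap\ell^\perp$. The second space has only one weight. The other two have dimension $\min(p,q)<\dim U$. This contradiction ends the proof. \qed

\section{Conformal flatness}\label{s:flat}

\subsection{Recurrence in the Cartan bundle}\label{ss:recurrence}

Two simple ideals of a Lie algebra which both project onto $\fg$ cannot commute, so they coincide. Hence the representation $\rho_y$ of Proposition \ref{prop:rep} is unique. It is therefore measurable, $A$-invariant and $C$-equivariant.

Given $\chi\ne0$, the graph of $\rho_y$ is also the unique such ideal of the algebra generated by the $\fm^\psi$ with $\psi$ independent of $\chi$. By Lemma \ref{lem:entropy}, $\rho_y$ is constant along the orbits of $\cN^{\R_{>0}\chi}$ in $Y$.

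By ergodicity there is $\rho$ such that $Y_1=\{y\in Y:\rho_y=\rho\}$ lies over a set of full measure. It is a principal bundle whose group $C_1$ is a closed subgroup of $Z\cap P$.

\begin{proposition}\label{prop:recurrence}
We have $s(a_0)=\rho(a_0)$. For almost every $y\in Y_1$, the orbit $e^{ta_0}y$ returns to a compact subset of $\hat X$ along times $t_k\to\infty$ with $t_{k+1}/t_k\to1$.
\end{proposition}

\begin{proof}
If $[\ell]\notin\Sigma$, then $C_1$ is compact. So $A$ preserves a probability measure on $Y_1$ above $\mu$, and we apply the ergodic theorem.

Assume that $\ell$ lies in a totally isotropic submodule. This submodule is preserved by $C_1$ and by $\tau(\fa)$. So $C_1$ is amenable, and $e^{\tau(\fa)}$ is a central subgroup of $C_1$. We construct a second group action from the Steinberg relations, in the spirit of \cite{DK}.

Let $\fg_s\supset\fa$ be a split simple subalgebra of $\fg$ of the same real rank \cite[7.2]{BT}. Let $G_s$ be the corresponding simply connected Chevalley group over $\R$. For a root vector $E\in\fg_s$, we have $(E,\rho(E))\in\fj$. By (a), the flow $y\mapsto y\exp t(E,\rho(E))$ is defined almost everywhere on $Y_1$, commutes with $C_1$, and induces a $\mu$-preserving flow on $X$. The same holds for $E\in\fa$, since that flow differs from the action of $A$ by elements of $e^{\tau(\fa)}$.

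These flows locally preserve the support in $\hat X$ of the natural measure class on $Y_1$, and $\kappa=0$ on this support. So they satisfy there the local relations of $G_s$, uniformly on compact sets. In particular the flows of $\fa$ are locally products of root flows. Hence the root flows together act ergodically on $(X,\mu)$.

Two non-opposite roots lie in a common sector. By Lemma \ref{lem:leaves}, the root flows therefore satisfy the Steinberg relations globally. We obtain an action of $\mathrm{St}\rtimes A$, where $\mathrm{St}$ is the Steinberg group. Since $\mathrm{St}$ is a perfect central extension of $G_s$ \cite[Theorem 10]{St}, the kernel of $\mathrm{St}\rtimes A\to G_s$ commutes with $\mathrm{St}$. By ergodicity, the fixed set of an element of this kernel is null or conull. So each local relation, being true on a set of positive measure, is true almost everywhere. The flows thus define an action of the universal cover $\widetilde G_s$ on $Y_1$, over an ergodic action on $(X,\mu)$.

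The group $\widetilde G_s$ has property (T) \cite[Section 3.5]{BHV}. A cocycle with amenable target over an ergodic probability preserving action of such a group is cohomologous to one with values in a compact group \cite[9.1.1]{Z84}. So for each $a\in\fa$, the orbit $y\exp(-ta,-t\rho(a))$ returns to a compact set with positive frequency. Comparing with \eqref{eq:tempered} gives $\tau(a)=0$, and the proposition follows.
\end{proof}

\subsection{Averaging}\label{ss:average}

Let $M'$ be a compact $\Gamma$-manifold, let $x'\in M'$, and let $S\subset D$ have positive measure. On the suspension of $M'$, start from the normalized Haar measure on $S\times\{x'\}$. Take a limit of its forward averages under $e^{ta_0}$. This limit projects to the Haar measure. It is invariant under $\exp\fn_{a_0}$, because $e^{-ta_0}$ contracts this group and translations are continuous in $L^1(G)$.

Then average over the centralizer of $a_0$ in $AN$, which is amenable. We obtain an $AN$-invariant probability measure which projects to the Haar measure, and we call it a \emph{limit measure} of $(S,x')$.

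All the measures used along the way have marginals of uniformly bounded density on $D$. So we may pass to the limit in the integral of a function which is continuous on $M'$, measurable on $D$, and dominated by an integrable function on $D$.

\subsection{Vanishing of the curvature}

Suppose that the curvature is non-zero at a point $x\in M$. Let $M'$ be the projectivization of $B\times_P\mathsf C$, and let $x'\in M'$ be the line spanned by the curvature at $x$. For a measure on the suspension of $M'$, consider the mean logarithmic expansion of the tautological line under $e^{a_0}$.

The curvature is a bounded invariant section. So this mean is non-positive after the first averaging of Section \ref{ss:average}. It does not change under elements commuting with $e^{a_0}$, so it is non-positive for a limit measure of $(D,x')$. Some $A$-ergodic component $\mu'$ of that measure has the same property and projects to an admissible measure $\mu$.

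Take a $\mu'$-typical point and read it in a frame $y\in Y_1$. We get a line $L\subset\mathsf C$. Since the tautological line is invariant, $L$ lies in one Oseledets space, of weight $\chi$ with $\chi(a_0)\le0$.

The measure $\mu'$ is $N$-invariant. So in the frame $y\cdot(u^{-1},k_u)$, the line $k_u^{-1}L$ also has weight $\chi$. As $k_u-1$ strictly shifts weights, $k_u$ fixes $L$. Thus $\fs^+$ kills $L$.

Since $\tau(a_0)=0$, the homomorphism $\tau$ vanishes on the elements of $\fs^+$ whose weight is positive on $a_0$. So $L$ is killed by $\rho(\fn_{a_0})$, and $\rho(a_0)$ acts on it by $\chi(a_0)\le0$. This contradicts Fact \ref{fact} and Lemma \ref{lem:nocurv}. Hence $M$ is conformally flat.

\section{Extension of the action}\label{s:ext}

The tractor bundle is now flat. So a homomorphism $\rho:\fg\to\so(\cT_x)$ extends by parallel transport to any simply connected open set containing $x$. The group $\Gamma$ acts on these homomorphisms by
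\[
\gamma\rho=\gamma_*\circ\rho\circ\Ad(\gamma^{-1}),
\]
where $\gamma_*:\so(\cT_x)\to\so(\cT_{\gamma x})$ is the natural map. Our goal is a non-trivial family $(\rho_x)_{x\in M}$ which is parallel and $\Gamma$-invariant.

\subsection{Adapted representations}

Let $Q^-$ be the minimal parabolic subgroup opposite to $AN$. We restrict attention to the $g\in G$ for which the distance from $\Gamma ge^{-ta_0}$ to a base point is $o(t)$. They form a conull set which is invariant on the right under $Q^-$. Define $\gamma_t\in\Gamma$ by $\gamma_tge^{-ta_0}\in D$. Say that a non-trivial $\rho$ is \emph{adapted} to $(g,x)$ if
\[
\big\|\gamma_t\circ\exp\big(-t\rho(\Ad_ga_0)\big):\cT_x\to\cT_{\gamma_tx}\big\|=e^{o(t)}\qquad(t\to+\infty).
\]
This notion is $\Gamma$-equivariant. It depends only on $gQ^-$, since $e^{ta_0}qe^{-ta_0}$ is bounded for $q\in Q^-$.

Fix a countable basis of simply connected open sets $U\subset M$. Let $E(U,\rho)\subset G/Q^-$ be the set of directions to which $\rho$ is adapted at every point of $U$. We keep only the pairs $(U,\rho)$ for which this set has positive Lebesgue measure. Put $E_x(\rho)=\bigcup_{U\ni x}E(U,\rho)$.

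\begin{lemma}\label{lem:partition}
There are countably many such pairs. For every $x\in M$, the sets $E_x(\rho)$ partition $G/Q^-$ up to a null set.
\end{lemma}

\begin{proof}
If $\rho$ and $\rho'$ are both adapted to $(g,x)$, the operators $\rho(\Ad_ga_0)$ and $\rho'(\Ad_ga_0)$ define the same increasing filtration of $\cT_x$, namely the filtration by growth rates. If this holds on a set of positive measure, it holds for all $g$ by analyticity. As $-a_0$ is conjugate to $a_0$, the decreasing filtrations also agree, and so $\rho=\rho'$. This proves disjointness and countability.

Let $\mathcal O\subset X$ be the image of the union of the sets $E(U,\rho)\times U$. We claim that $\mu(\mathcal O)=1$ for every admissible $\mu$. Let $y=[g,b]\in Y_1$ be typical, with $b$ over $x$, and put $\rho_x=b\,(\rho\circ\Ad_{g^{-1}})\,b^{-1}$.

By Proposition \ref{prop:rep}, $\rho(a_0)$ has no positive eigenvalue on $T$. So the points near $x$ lie under frames $y\exp v$, where $v\in\fh$ is small and has only non-positive $\rho(a_0)$-eigenvalues. By \eqref{eq:equiv}, $e^{ta_0}(y\exp v)$ stays in a compact set along the times $t_k$ of Proposition \ref{prop:recurrence}. The norm in the definition is thus bounded along these times. Since $t_{k+1}/t_k\to1$, the representation $\rho_x$ is adapted to $g$ on a neighborhood of $x$.

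The frame $y\cdot(u^{-1},k_u)$ belongs to $Y_1$, and $(u^{-1},k_u)$ normalizes the graph of $\rho$. So this frame defines the same $\rho_x$. This holds almost everywhere for each $u$ in a simple root group, and hence for each $u\in N$. By Fubini's theorem, $\rho_x$ is adapted to $guQ^-$ near $x$ for almost every $u\in N$. Therefore some $E(U,\rho_x)$ with $x\in U$ has positive measure and contains $gQ^-$. The claim follows.

If the sets $E_x(\rho)$ missed a set of positive measure, then after translating by $\Gamma$ we would find $S\subset D$ of positive measure and $x'\in M$ with $S\times\{x'\}$ disjoint from $\mathcal O$. The set $\mathcal O$ is invariant under the centralizer of $a_0$, by the same argument as for $Q^-$. It is a countable union of products of a measurable set by an open set. So a limit measure of $(S,x')$ would give no mass to $\mathcal O$, against the claim.
\end{proof}

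Let $\theta(x,\rho)$ be the measure of $E_x(\rho)$ for the $K$-invariant probability measure. Fix $c>0$. By Lemma \ref{lem:partition}, every point has a neighborhood $U$ for which finitely many of the sets $E(U,\rho)$ have total measure greater than $1-c$. Only these representations can satisfy $\theta\ge c$ at a point of $U$. By compactness of $M$:
\begin{equation}\label{eq:finite}
\begin{gathered}
\text{the pairs $(\rho,\rho')$ with $\theta(x,\rho)\ge c$ and $\theta(x,\rho')\ge c$ for some $x$}\\
\text{define finitely many classes in $\Hom(\fg,\fh)^2/H$.}
\end{gathered}
\end{equation}

\subsection{Uniqueness}

\begin{lemma}\label{lem:unique}
For every $x$ there is exactly one $\rho$ with $\theta(x,\rho)>0$.
\end{lemma}

\begin{proof}
Suppose that the partition at $x$ is not trivial. For a simple root $\alpha$, let $Q_\alpha^-$ be the parabolic subgroup generated by $Q^-$ and the root group of $\alpha$. These subgroups generate $G$. So there are $\alpha$ and $\rho\ne\rho'$ such that $E_x(\rho)$ and $E_x(\rho')$ both have positive measure in $gQ_\alpha^-/Q^-$, for a set of $g$ of positive measure.

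Put $a=a_\alpha$, which is non-zero since the rank is at least $2$. Almost every point of $G/Q^-$ has the form $ulQ^-$, where $u\in\exp\fn_a$ and $l$ commutes with $a$. We have
\[
ge^{-ta}ulQ^-=g\,(e^{-ta}ue^{ta})\,lQ^-,\qquad e^{-ta}ue^{ta}\to1 .
\]
So for a measurable set $E\subset G/Q^-$, the measure of $e^{ta}g^{-1}E$ converges in $L^1_{\rm loc}(dg)$ to that of $\{l:glQ^-\in E\}$. Fix $t_k\to\infty$ along which the convergence holds almost everywhere for our two sets. By mixing, the sequence $\Gamma ge^{-t_ka}$ is dense for almost every $g$.

Hence we can choose $g$, a relatively compact open set $O\subset G$, and elements
\[
\gamma_k=h_ke^{t_ka}g^{-1}\in\Gamma
\]
along a subsequence, with two properties. The $h_k\in O$ accumulate at every point of $O$. The numbers $\theta(\gamma_kx,\gamma_k\rho)$ and $\theta(\gamma_kx,\gamma_k\rho')$ are bounded below.

Let $G_1<G$ be the stabilizer of the class of $(\rho,\rho')$ in $\Hom(\fg,\fh)^2/H$. By \eqref{eq:finite}, the $\gamma_k$ lie in finitely many cosets of $G_1$. The group $G_1$ is semi-algebraic. By Chevalley's theorem it has finite index in the stabilizer of a line $[v]$ in some module. So the $\gamma_k[v]$ stay in a finite subset $F$ of $G[v]$.

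The lines $e^{t_ka}g^{-1}[v]$ converge to a line $\zeta$, and then $O\zeta\subset F$. So $\zeta$ is fixed by $G$ and belongs to $G[v]$. This shows that $G_1=G$.

By the Levi decomposition, there is then a representation $\rho''$ such that $\ad\rho''(E)$ induces $\ad E$ on both $\rho(\fg)$ and $\rho'(\fg)$. The difference $\rho''-\rho$ is a homomorphism from $\fg$ to the centralizer of $\rho$, whose real rank is at most $1$. So it is zero. In the same way $\rho''=\rho'$, a contradiction.
\end{proof}

Let $\rho_x$ be the representation given by Lemma \ref{lem:unique}. The family $(\rho_x)$ is $\Gamma$-invariant by uniqueness, and it is parallel by the definition of $E(U,\rho)$. So the holonomy of the $(H,\EE)$-structure of $M$ centralizes a non-trivial representation $\rho:\fg\to\fh$. This proves point (1) of Theorem \ref{thm:main}.

The vector fields $\rho(\fg)$ of $\EE$ therefore descend to $M$, where they are complete. We get a conformal action of $\widetilde G$, for which the developing map is equivariant. The invariance of $(\rho_x)$ means that each $\gamma\in\widetilde\Gamma$ acts through $\Gamma$ as $\gamma\,k(\gamma)$, where $k$ is a homomorphism into the centralizer $\mathcal Z$ of $\widetilde G$ in $\Conf(M)$.

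\section{The global geometry}\label{s:global}

\subsection{The developing map}

The holonomy lies in $Z$, so $\Sigma$ defines a closed subset $\Sigma_M\subset M$. A $Z$-invariant metric on $\EE^\circ$ defines a metric on $M^\circ=M\setminus\Sigma_M$.

This metric is complete. Indeed, a path of finite length which leaves every compact subset of $M^\circ$ accumulates at a point of $\Sigma_M$. By the domination in Lemma \ref{lem:metric}, it eventually stays in a chart around that point and converges to it. This contradicts the completeness of $\EE^\circ$.

Since $\Sigma$ has codimension at least $2$, the preimage of $M^\circ$ in the universal cover $\widetilde M$ is connected. The developing map is a covering from this preimage onto $\EE^\circ$.

Outside the two exceptional cases of the theorem, $\EE^\circ$ is simply connected, and the covering is injective. In the exceptional cases, if $\Sigma_M=\emptyset$, then $\widetilde M$ is the universal cover of $\EE^\circ$, as stated. This always happens in Lorentzian signature, where $Z$ is compact. If $\fg=\fsl(3,\R)$, $(p,q)=(2,2)$ and $\Sigma_M\ne\emptyset$, then a small meridian of $\Sigma$ lifts to a closed loop. Such a meridian generates $\pi_1(\EE^\circ)=\mathbf Z/2$, so the covering is again injective.

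A local diffeomorphism which is injective on a dense open set is injective. So in the remaining cases $M=\Delta\backslash\Omega$, where $\EE^\circ\subset\Omega\subset\EE$ and $\Delta<Z$ acts freely and properly on $\Omega\simeq\widetilde M$.

Let a point of $L_\Delta$ correspond to the totally isotropic submodule $W$. There are $\delta_j\in\Delta$ such that $\delta_j/\|\delta_j\|$ converges to an operator with image $W$, whose kernel is the orthogonal of a totally isotropic submodule. So every ray of $W$ is the limit of $\delta_j[v]$ for some $[v]\in\EE^\circ$. Properness forces $\Omega\subset\Omega_\Delta$.

Then $M$ is a compact open subset of the connected Hausdorff space $\Delta\backslash\Omega_\Delta$. Hence $\Omega=\Omega_\Delta$, and $\Delta$ is convex cocompact. This proves point (3).

\subsection{Conclusion}

It remains to show that $k(\widetilde\Gamma)$ is relatively compact. If $\Sigma_M=\emptyset$, the group $\mathcal Z$ preserves the Riemannian metric of $M=M^\circ$, so it is compact. Otherwise $\widetilde M=\Omega_\Delta$, and Liouville's theorem gives $\mathcal Z=N_Z(\Delta)/\Delta$.

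If $\Delta$ is infinite, $N_Z(\Delta)$ acts properly on the convex hull of $L_\Delta$, on which $\Delta$ is cocompact. So $\mathcal Z$ is compact. If $\Delta$ is finite, the preimage of $k(\widetilde\Gamma)$ in $Z$ has property (T), because $\widetilde\Gamma$ has. It therefore fixes a point of the real hyperbolic space $\HH$ \cite[Section 2.7]{BHV}, and is relatively compact. This proves point (2) and completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
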